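\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\def\WW{{\mathrm W}}
\def\Rc{{\mathrm {Rc}}}
\def\SS{{\mathrm S}}
\def\id{\mathrm{Id}}
\def\Vol{\mathrm{Vol}}
\def\dv{\operatorname{div}}
\def\HH{\mathbb H}
\def\CH{\mathbb{CH}}

\begin{document}

\title{Einstein Four-Manifolds of Non-Positive Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp inequalities between the volume, Euler characteristic and signature of closed Einstein four-manifolds with negative Ricci curvature. When the sectional curvature is non-positive, we obtain an upper bound for $\chi$ that is attained exactly by the locally symmetric metrics. We also show that $\chi\geq\frac{21}{8}|\tau|$, improving a theorem of Gursky and LeBrun. Under any one of three curvature conditions, we prove the Miyaoka--Yau inequality $\chi\geq 3\tau$, with equality only for complex hyperbolic metrics. No complex structure or Seiberg--Witten invariant is assumed.
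\end{abstract}
\maketitle

\section{Introduction}
An Einstein manifold is a Riemannian manifold $(M,g)$ whose Ricci curvature $\Rc$ is a constant multiple of $g$. A basic question in dimension four is how much a sign condition on the sectional curvature $K$ restricts such a manifold. Throughout, $M$ is closed, connected, oriented and four-dimensional, with Euler characteristic $\chi$ and signature $\tau$.

For $\Rc=g$ and $K\geq0$, it was long conjectured that $M$ is covered by $\mathbb S^4$, $\mathbb{CP}^2$ or $\mathbb S^2\times\mathbb S^2$ with its symmetric metric. Pinching theorems in this direction were proved by X. Cao and H. Tran \cite{ct} and by the authors cited there. Other partial results are in \cite{gl,cheng,gm}. A proof of the full conjecture has recently been given in the preprints \cite{oa1,oa2}.

Much less is known about the dual case, $\Rc=-g$ and $K\leq0$. The symmetric models are now the real hyperbolic space $\HH^4$, the complex hyperbolic plane $\CH^2$, and the bidisk $\HH^2\times\HH^2$. Their quotients are not the only examples, since Fine and Premoselli \cite{fp} constructed negatively curved Einstein four-manifolds that are not locally symmetric. One therefore looks for sharp inequalities that single out the symmetric metrics. For $\HH^4$, the Gauss--Bonnet formula provides one. For $\CH^2$, the Miyaoka--Yau inequality for K\"ahler--Einstein surfaces \cite{yau} suggests the following.

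\begin{conj}\label{conjMY}
If $\Rc=-g$ and $K\leq 0$, then $\chi\geq3|\tau|$, with equality only if $(M,g)$ is covered by $\CH^2$.
\end{conj}

Under these hypotheses, Hitchin \cite{hitchin} proved that $\chi\geq(3/2)^{3/2}|\tau|$. Gursky and LeBrun \cite{gl} raised the coefficient to $15/8$, using the pointwise bound $|\WW^+|+|\WW^-|\leq|\SS|/\sqrt6$ for the Weyl curvature in terms of the scalar curvature $\SS$. That bound also gives $\Vol(M)\geq\frac{12}5\pi^2\chi$. Di Cerbo \cite{dc} showed that if it is saturated at every point, then $M$ is covered by the bidisk. The sharp coefficient $3$ is known for negatively $\frac14$-pinched metrics, by Ville \cite{ville}. LeBrun \cite{lebrun95} proved $\chi\geq3\tau$ for Einstein manifolds carrying an almost complex structure with non-zero Seiberg--Witten invariant.

Our first theorem assumes only $K\leq0$. Let $K_{\max}(p)$ denote the largest sectional curvature at $p$.

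\begin{theorem}\label{main1}
Suppose that $\Rc=-g$ and $K\leq0$. Then the following hold.
\begin{itemize}
\item[a.] We have
\[4\pi^2\chi\leq\int_M(1+2K_{\max})\,dv,\]
with equality if and only if $(M,g)$ is covered by $\HH^4$, $\CH^2$ or $\HH^2\times\HH^2$.
\item[b.] $\Vol(M)\geq2\pi^2(2\chi+|\tau|)$, with equality if and only if $(M,g)$ is covered by $\HH^2\times\HH^2$.
\item[c.] $\chi\geq\frac{21}8|\tau|$.
\end{itemize}
\end{theorem}

Our second theorem gives the sharp coefficient.

\begin{theorem}\label{main2}
Suppose that $\Rc=-g$ and that one of the following conditions holds on all of $M$:
\begin{itemize}
\item[a.] $K\leq-\frac1{12}$;
\item[b.] $K\leq0$, and the lowest eigenvalue of $\WW^+$ is simple;
\item[c.] $\det\WW^+\leq0$.
\end{itemize}
Then $\Vol(M)\geq2\pi^2(2\chi+3\tau)$, with equality if and only if $g$ is K\"ahler for the given orientation, possibly after passing to a double cover. Moreover,
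\[\chi\geq3\tau,\]
with equality if and only if $(M,g)$ is covered by $\CH^2$ with its complex orientation.
\end{theorem}

\begin{remark}
In this normalization $\CH^2$ has $K_{\max}=-\frac16$. Condition (a) holds for every negatively curved Einstein metric that is pointwise $\frac2{11}$-pinched. It does not depend on the orientation, so it gives $\chi\geq3|\tau|$. Condition (c) requires no sign on $K$. Conditions (b) and (c) mirror the hypotheses of a simple largest eigenvalue and of a positive determinant, under which Catino--Dameno \cite{cd}, Wu \cite{wu} and LeBrun \cite{lebrun21} obtain conformally K\"ahler metrics.
\end{remark}

\begin{remark}
Conjecture \ref{conjMY} is not proved here in full. The best coefficient under $K\leq0$ now lies between $2.625$ and $3$. We do not claim that the constants $\frac{21}8$ and $-\frac1{12}$ are optimal.
\end{remark}

The proofs use the Einstein equation to bound $\int|\WW^\pm|^2$ well below what is possible pointwise. As in \cite{ct}, we start from the elliptic equation for the curvature. Instead of evaluating it at an extremal plane, we integrate the resulting inequality for the lowest eigenvalue of $\WW^+$. This already gives Theorem \ref{main1}(a). Where that eigenvalue is simple, its eigenform defines an almost complex structure up to sign. By the second Bianchi identity, the Lee vector field of this structure and the gradient of the eigenvalue are combinations of the same two vectors. We add their divergence formulas, with weights chosen so that the derivative terms form a non-negative quadratic form.

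Section \ref{prelim} fixes notation and identifies the metrics that occur in the equality cases. Section \ref{estimates} constructs the weights and proves the integral inequality. Section \ref{rigidity} deduces the two theorems.

\section{Preliminaries}\label{prelim}
\subsection{\textbf{Curvature decomposition}}
It is convenient to keep the scale free, so let
\[\Rc=-3\kappa g,\qquad \SS=-12\kappa,\qquad\kappa>0.\]
The curvature operator preserves the splitting $\wedge^2=\wedge^+\oplus\wedge^-$ and acts on $\wedge^\pm$ as $\WW^\pm-\kappa\,\id$. The operators $\WW^\pm$ are symmetric and trace-free, and $|\WW^\pm|^2$ is the sum of the squares of their eigenvalues. Let $\lambda^\pm\geq0$ be their largest eigenvalues. The unit decomposable $2$-forms are exactly the forms $(\omega^++\omega^-)/\sqrt2$ with $\omega^\pm\in\wedge^\pm$ of unit length. Hence
\begin{equation}\label{Kmax}
\lambda^++\lambda^-=2(K_{\max}+\kappa).
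\end{equation}

We write the eigenvalues of $\WW^+$ as
\[-2a\ \leq\ a-b\ \leq\ a+b,\qquad 0\leq b\leq3a.\]
The functions $a$ and $b$ are Lipschitz, and
\[|\WW^+|^2=6a^2+2b^2,\qquad\lambda^+=a+b,\qquad\det\WW^+=-2a(a^2-b^2).\]
The lowest eigenvalue is simple exactly on the open set $U=\{b<3a\}$. On $U$ the function $a$ is smooth and positive.

We use the following standard facts \cite{besse,derd,lebrun21}. The Gauss--Bonnet and signature formulas read
\begin{align}
8\pi^2\chi&=\int_M\big(|\WW^+|^2+|\WW^-|^2+6\kappa^2\big)dv,\label{euler}\\
12\pi^2\tau&=\int_M\big(|\WW^+|^2-|\WW^-|^2\big)dv.\label{sign}
\end{align}
The second Bianchi identity gives $\delta\WW^+=0$. Consequently, with $\Delta=-\nabla^*\nabla$,
\begin{equation}\label{weitz}
\Delta\WW^+=-6\kappa\WW^+-6(\WW^+)^2+2|\WW^+|^2\id.
\end{equation}
Finally, every self-dual $2$-form $\omega$ satisfies
\begin{equation}\label{hodge}
(d\delta+\delta d)\omega=\nabla^*\nabla\omega-2\WW^+(\omega)-4\kappa\,\omega.
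\end{equation}

\subsection{\textbf{Examples}}
We say that $\WW^+$ or $\WW^-$ is of \emph{K\"ahler type} if its eigenvalues are $(-2\kappa,\kappa,\kappa)$ at every point. Its squared norm is then $6\kappa^2$. This holds for $\WW^+$ on every K\"ahler--Einstein surface. The symmetric models are as follows.
\[
\begin{array}{c|c|c|c}
&\WW^+&\WW^-&K_{\max}\\ \hline
\HH^4&0&0&-\kappa\\
\CH^2&\text{K\"ahler type}&0&-\kappa/2\\
\HH^2\times\HH^2&\text{K\"ahler type}&\text{K\"ahler type}&0
\end{array}
\]

\subsection{\textbf{Classification by the eigenvalues of $\WW^\pm$}}
The next fact is well known (compare \cite{derd}).

\begin{prop}\label{parallel}
If $\WW^+$ is of K\"ahler type, then $g$ is K\"ahler for the given orientation, on $M$ or on a double cover. If each of $\WW^\pm$ is zero or of K\"ahler type, then, up to orientation, $(M,g)$ is covered by the corresponding model above.
\end{prop}
\begin{proof}
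If $\WW^+$ is of K\"ahler type, then $(\WW^+)^2=-\kappa\WW^++2\kappa^2\id$, so \eqref{weitz} gives $\Delta\WW^+=0$. As $M$ is closed, $\WW^+$ is parallel. Its lowest eigenspace is then a parallel line in $\wedge^+$, which proves the first claim. In the second case the whole curvature tensor is parallel. A simply connected symmetric space is determined by its curvature tensor at one point, and the second claim follows.
\end{proof}

\section{Estimates}\label{estimates}
\subsection{Algebraic Estimates}
Consider the triangle
\[D=\{(a,b):\ 0\leq b\leq3a,\ \ a+b\leq\tfrac32\},\]
on which $b\leq\frac98$. Our main weight is the continuous function
\[
\varphi(a)=\begin{cases}
0,& 0\leq a\leq\frac5{12},\\
3a-\frac54,&\frac5{12}\leq a\leq\frac78,\\
2a-\frac38,&\frac78\leq a\leq1,\\
\frac{13}8,&a\geq1.
\end{cases}
\]
The first lemma will control the derivative terms. At a corner, $\varphi'$ may be either one-sided derivative.

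\begin{lemma}\label{alg1}
On $D$ we have $b^2(3a\varphi'+7\varphi)^2\leq32(9a^2-b^2)(2-\varphi)$.
\end{lemma}
\begin{proof}
This is clear on the first piece of $\varphi$. On the other pieces, since $b\leq\frac32-a$, it suffices to prove
\begin{equation}\label{alg1a}
(3-2a)^2(3a\varphi'+7\varphi)^2\leq32(8a-3)(4a+3)(2-\varphi).
\end{equation}

\textbf{Case 1:} $\frac5{12}\leq a\leq\frac78$. Put $t=8a-3\in[\frac13,4]$. Then \eqref{alg1a} says that $f(t)\geq0$, where
\begin{align*}
f(t)&=512\,t(t+9)(17-3t)-25(3t+2)^2(9-t)^2\\
&=-8100+55836t-18045t^2+2214t^3-225t^4.
\end{align*}
The quadratic $f''=-36090+13284t-2700t^2$ has negative discriminant, so $f$ is concave. Also $f(\frac13)>8500$ and $f(4)=10620$.

\textbf{Case 2:} $\frac78\leq a\leq\frac32$. On the last two pieces,
\[0\leq3a\varphi'+7\varphi\leq\tfrac{139}8,\quad(8a-3)(4a+3)\geq26,\quad2-\varphi\geq\tfrac38(3-2a)^2.\]
The last inequality is clear for $a\geq1$. For $a\leq1$ it is $(y-1)(5-3y)\geq0$, where $y=3-2a\in[1,\frac54]$. Since $(\frac{139}8)^2<312=32\cdot26\cdot\frac38$, we obtain \eqref{alg1a}.
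\end{proof}

The second lemma will control the terms without derivatives. Set
\[w=6a^2+2b^2,\qquad E_\kappa=3a^3(a-\kappa)+(\varphi(a)-1)a^2b^2.\]

\begin{lemma}\label{alg2}
On $D$ we have:
\begin{enumerate}
\item $4E_1\geq w-6$, with equality only at $(1,0)$;
\item $\frac{16}3E_{3/4}\geq w-\frac{27}{16}-\frac94(a+b)$, with equality only at $(\frac34,0)$;
\item $\frac{512}{189}E_{3/4}\geq w-\frac92$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Half the difference of the two sides is
\[\Phi=3(1-a)^2(2a^2+2a+1)-\big(1-2(\varphi-1)a^2\big)b^2.\]
For $a\geq1$ the coefficient of $b^2$ is at least $\frac14$, and the claim is clear. For $a\leq\frac5{12}$ the first term equals $3(1-a^2-2a^3+2a^4)>2$, while $(1+2a^2)b^2<2$.

For $\frac5{12}\leq a<1$, the function $\Phi$ is affine in $b^2$ and positive at $b=0$. So we may take $b=\frac32-a$. Put $t=1-a$. If $\frac18\leq t\leq\frac7{12}$, then
\[8\Phi=(1-7t+5t^2)^2+t^2(20-50t+83t^2-48t^3),\]
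and the last factor is at least $20-50t+55t^2>0$. If $0<t\leq\frac18$, then
\[16\Phi=(1-11t)^2+t^2(56-260t+180t^2-64t^3)>0.\]

(2) The difference of the two sides is
\[\Phi=(a-\tfrac34)^2(16a^2+12a+3)+b\Big[\tfrac94-\big(2+\tfrac{16}3(1-\varphi)a^2\big)b\Big].\]
For $a\geq\frac34$ we have $\varphi\geq1$ and $b\leq\frac34$, so the bracket is positive and the claim follows.

On $[0,\frac5{12}]$ the first term has second derivative $192a^2-72a-12<0$. It is therefore at least the smaller of its endpoint values, which is $\frac{97}{81}$. The second term is at least $b(\frac94-\frac{79}{27}b)\geq-\frac{75}{64}$. Thus $\Phi>0$ there.

For $\frac5{12}\leq a<\frac34$, the function $\Phi$ is concave in $b$ and positive at $b=0$. At $b=\frac32-a$, with $t=\frac34-a\in(0,\frac13]$, we have
\[\Phi=\big(\tfrac34-\tfrac{31}8t+2t^2\big)^2+t^2\big(\tfrac{63}{64}-\tfrac52t+12t^2-16t^3\big)>0.\]

(3) Let $\gamma=\frac{512}{189}\in(\frac83,3)$ and $\Phi=\gamma E_{3/4}-w+\frac92$. For $a\leq\frac5{12}$,
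\[\Phi\geq\tfrac92-9a^3(\tfrac34-a)-6a^2-(2+3a^2)b^2\geq4.5-0.22-1.05-3.2>0.\]

For $\frac5{12}\leq a\leq\frac78$ the coefficient of $b^2$ in $\Phi$ is negative, so we may take $b=\frac32-a$. Then
\[\Phi=a(a-\tfrac34)\big[3\gamma(a^3-2a^2+\tfrac94a)-8\big].\]
The bracket is increasing in $a$ and vanishes at $a=\frac34$. Hence $\Phi\geq0$.

For $a\geq\frac78$ we have $\gamma(\varphi-1)a^2\geq\frac34$, and so
\begin{align*}
\Phi&\geq8a^3(a-\tfrac34)-6a^2-\tfrac54(\tfrac32-a)^2+\tfrac92\\
&=8a(a-\tfrac34)(a^2-1)+\tfrac34(\tfrac32-a)^2.
\end{align*}
This is non-negative if $a\geq1$. If $t=1-a\in[0,\frac18]$, it is at least
\[-16t(\tfrac14-t)+\tfrac34(\tfrac12+t)^2=\tfrac3{16}-\tfrac{13}4t+\tfrac{67}4t^2>0.\qedhere\]
\end{proof}

\subsection{Differential Estimates}
Near a point of $U$, choose a smooth form $\omega_0\in\wedge^+$ with $\WW^+(\omega_0)=-2a\omega_0$ and $|\omega_0|^2=2$. Let $J_0$ be the corresponding orthogonal almost complex structure, and put
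\[\theta=J_0(\dv J_0),\qquad\dv J_0=\sum_k(\nabla_{e_k}J_0)e_k,\]
where $\{e_k\}$ is an orthonormal frame. This is the Lee vector field of $J_0$, up to a sign convention. It is unchanged when $\omega_0$ is replaced by $-\omega_0$, so it is a smooth vector field on all of $U$.

At a given point of $U$, complete $\omega_0$ to an orthogonal basis of $\wedge^+$ by eigenforms $\omega_1,\omega_2$ of norm $\sqrt2$, with eigenvalues $a+b$ and $a-b$. Let $J_1,J_2$ be the corresponding complex structures on the tangent space. Write
\[\nabla\omega_0=\alpha_1\otimes\omega_1+\alpha_2\otimes\omega_2,\qquad X_i=J_0J_i\alpha_i^\sharp.\]
Then $|X_i|=|\alpha_i|$ and $\theta=X_1+X_2$.

Formula \eqref{divtheta} below is a version of a classical identity of almost Hermitian geometry. Eigenframe formulas such as \eqref{grada} go back to Derdzi\'nski \cite{derd}.

\begin{lemma}\label{identities}
On $U$ we have
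\begin{align}
2\nabla a&=(3a+b)X_1+(3a-b)X_2,\label{grada}\\
\Delta a&=6a(a-\kappa)-2b^2+(3a+b)|X_1|^2+(3a-b)|X_2|^2,\label{lapa}\\
\dv\theta&=4(a-\kappa)-2\langle X_1,X_2\rangle.\label{divtheta}
\end{align}
\end{lemma}
\begin{proof}
Differentiating $\WW^+(\omega_0)=-2a\omega_0$ gives
\begin{equation}\label{dW}
(\nabla\WW^+)(\omega_0)=-2\,da\otimes\omega_0-(3a+b)\alpha_1\otimes\omega_1-(3a-b)\alpha_2\otimes\omega_2.
\end{equation}
Since $\delta\WW^+=0$, the contraction of the $1$-form factor with the $2$-form factor vanishes. That is,
\[2J_0\nabla a+(3a+b)J_1\alpha_1^\sharp+(3a-b)J_2\alpha_2^\sharp=0.\]
Applying $J_0$ proves \eqref{grada}.

Next, \eqref{dW} gives $-4\,da=\langle(\nabla\WW^+)\omega_0,\omega_0\rangle$. Taking the divergence and using \eqref{dW} again,
\[-4\Delta a=\langle(\Delta\WW^+)\omega_0,\omega_0\rangle-4(3a+b)|\alpha_1|^2-4(3a-b)|\alpha_2|^2.\]
By \eqref{weitz}, the first term on the right is $24\kappa a-24a^2+8b^2$. This proves \eqref{lapa}.

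Finally, the product rule gives $\dv\theta=-|\theta|^2+\langle\omega_0,d\delta\omega_0\rangle$. Since $\omega_0$ is self-dual, $\delta d\omega_0=*\,d\delta\omega_0$. As $|\omega_0|$ is constant, \eqref{hodge} now yields
\[\langle\omega_0,d\delta\omega_0\rangle=\tfrac12|\nabla\omega_0|^2+4(a-\kappa)=|X_1|^2+|X_2|^2+4(a-\kappa).\]
Subtracting $|\theta|^2=|X_1+X_2|^2$ proves \eqref{divtheta}.
\end{proof}

Outside $U$ we retain an inequality.

\begin{lemma}\label{measure}
The distribution $\mu=\Delta a-6a(a-\kappa)+2b^2$ is a non-negative measure on $M$.
\end{lemma}
\begin{proof}
Given $p\in M$, take a unit eigenform for the lowest eigenvalue at $p$. Extend it to a form $\omega$ by parallel transport along radial geodesics. Then $\nabla\omega$ and $\Delta\omega$ vanish at $p$. The smooth function $f=-\frac12\langle\WW^+\omega,\omega\rangle$ satisfies $f\leq a$ and $f(p)=a(p)$. By \eqref{weitz},
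\[\Delta f(p)=\big(6a(a-\kappa)-2b^2\big)(p).\]
Thus $\Delta a\geq6a(a-\kappa)-2b^2$ in the barrier sense. The right side is continuous, so the inequality also holds in the sense of distributions.
\end{proof}

We now combine these formulas.

\begin{prop}\label{integral}
Let $F,h$ be continuous, piecewise $C^1$ functions on a compact interval containing the range of $a$, and put $G=F+\frac32ah$. Assume that:
\begin{enumerate}
\item $F=0$, $h\geq0$ and $h'\geq0$ near every value taken by $a$ on $M\setminus U$;
\item at every point of $U$, we have $3aG'\geq G$, $\,2G\geq F$, and
\[b^2(3aF'-2F)^2\leq4(9a^2-b^2)(3aG'-G)(2G-F).\]
\end{enumerate}
Then
\[\int_M\big(2G(a)(a-\kappa)-h(a)b^2\big)\,dv\leq0.\]
\end{prop}
\begin{proof}
By (1), the field $F(a)\theta$ has compact support in $U$. It is Lipschitz, so its divergence integrates to zero. Testing Lemma \ref{measure} against the Lipschitz function $h(a)$ gives
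\[0=\int_M\Big(h'|\nabla a|^2+h\big(6a(a-\kappa)-2b^2\big)\Big)dv+\int_Mh\,d\mu.\]
Add these two identities. By (1), the integrals of $h'|\nabla a|^2dv$ and $h\,d\mu$ over $M\setminus U$ are non-negative. Discarding them and using Lemma \ref{identities}, we get
\[0\geq\int_M\big(4G(a)(a-\kappa)-2h(a)b^2\big)dv+\int_UQ\,dv,\]
where
\begin{align*}
Q={}&F'\langle\nabla a,\theta\rangle+h'|\nabla a|^2-2F\langle X_1,X_2\rangle\\
&+h\big((3a+b)|X_1|^2+(3a-b)|X_2|^2\big).
\end{align*}
The corners of $F$ and $h$ cause no difficulty, because $\nabla a=0$ almost everywhere on each level set of $a$.

Put $e=\frac b{3a}\in[0,1)$, $P=\frac2{3a}\nabla a$ and $T=X_2-X_1$. By \eqref{grada}, $\theta=P+eT$. Hence
\begin{align*}
4\langle X_1,X_2\rangle&=|P|^2+2e\langle P,T\rangle-(1-e^2)|T|^2,\\
(1+e)|X_1|^2+(1-e)|X_2|^2&=\tfrac12\big(|P|^2+(1-e^2)|T|^2\big).
\end{align*}
Substituting, we find
\[2Q=(3aG'-G)|P|^2+e(3aF'-2F)\langle P,T\rangle+(1-e^2)(2G-F)|T|^2.\]
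Condition (2) says precisely that this quadratic form is non-negative.
\end{proof}

\begin{coro}\label{Eineq}
If $\lambda^+\leq\frac32$ on $M$, then $\int_ME_\kappa(a,b)\,dv\leq0$.
\end{coro}
\begin{proof}
Here $(a,b)$ takes values in $D$. Choose $F=3a^3\varphi$ and $h=2a^2(1-\varphi)$. Then $G=3a^3$ and $2G(a)(a-\kappa)-hb^2=2E_\kappa$.

On $M\setminus U$ we have $b=3a$, so $a\leq\frac38<\frac5{12}$. Thus condition (1) of Proposition \ref{integral} holds. Moreover,
\begin{gather*}
3aG'-G=24a^3,\qquad2G-F=3a^3(2-\varphi),\\
3aF'-2F=3a^3(3a\varphi'+7\varphi),
\end{gather*}
so condition (2) follows from Lemma \ref{alg1}.
\end{proof}

\section{Rigidity}\label{rigidity}
We first prove estimates involving only $\WW^+$. Reversing the orientation gives the same statements for $\WW^-$. All of them are invariant under rescaling, so in each proof we may choose $\kappa$.

\begin{theorem}\label{half1}
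Suppose that $\Rc=-3\kappa g$ and $\lambda^+\leq2\kappa$. Then
\begin{align}
\int_M|\WW^+|^2dv&\leq6\kappa\int_M\lambda^+dv,\label{A}\\
\int_M|\WW^+|^2dv&\leq3\kappa\int_M(\kappa+\lambda^+)\,dv,\label{B}\\
\int_M|\WW^+|^2dv&\leq8\kappa^2\,\Vol(M).\label{C}
\end{align}
Equality holds in \eqref{A} if and only if $\WW^+$ is zero or of K\"ahler type. It holds in \eqref{B} if and only if $\WW^+$ is of K\"ahler type.
\end{theorem}
\begin{proof}
From $b\leq3a$ and $a+b\leq2\kappa$ we get $b\leq\frac32\kappa$. Since $\Delta a$ has total integral zero, Lemma \ref{measure} gives
\[\int_M\big(6\kappa\lambda^+-|\WW^+|^2\big)dv=\mu(M)+\int_M2b(3\kappa-2b)\,dv\geq0,\]
which is \eqref{A}.

Suppose equality holds. Then $\mu=0$, and by continuity either $b\equiv\frac32\kappa$ or $b\equiv0$. In the first case $a\equiv\frac12\kappa$, so $\mu=6\kappa^2dv$, a contradiction. Thus $b\equiv0$ and $U=\{a>0\}$. By \eqref{lapa}, $X_1=X_2=0$ on $U$. By \eqref{grada}, $a$ is then locally constant on $U$, and hence constant on $M$. Finally, $\mu=0$ forces $a\equiv0$ or $a\equiv\kappa$.

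For the other two estimates, rescale so that $\kappa=\frac34$. Then $\lambda^+\leq\frac32$, and Corollary \ref{Eineq} gives $\int_ME_{3/4}\,dv\leq0$. Integrating parts (2) and (3) of Lemma \ref{alg2} proves \eqref{B} and \eqref{C}. Equality in \eqref{B} forces $(a,b)\equiv(\kappa,0)$. The converse statements are immediate.
\end{proof}

\begin{theorem}\label{half2}
Suppose that $\Rc=-3\kappa g$ and that one of the following holds on all of $M$:
\begin{itemize}
\item[a.] $\lambda^+\leq\frac32\kappa$;
\item[b.] $\lambda^+\leq2\kappa$, and the lowest eigenvalue of $\WW^+$ is simple;
\item[c.] $\det\WW^+\leq0$.
\end{itemize}
Then
\[\int_M|\WW^+|^2dv\leq6\kappa^2\,\Vol(M),\]
with equality if and only if $\WW^+$ is of K\"ahler type.
\end{theorem}
\begin{proof}
Rescale so that $\kappa=1$. In each case it suffices to find a continuous function $Z(a,b)$ such that $\int_MZ\,dv\leq0$ and
\begin{equation}\label{Z}
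Z-(3a^2+b^2-3)\geq0
\end{equation}
on $M$, with equality only where $(a,b)=(1,0)$.

\textbf{Case a.} Take $Z=2E_1$, and apply Corollary \ref{Eineq} and Lemma \ref{alg2}(1).

\textbf{Case b.} Now $U=M$ and $0<a\leq2$. Choose $F=6a^{2/3}$ and $h=-2a^{-1/3}$, so that $G=3a^{2/3}$. Then $3aG'-G>0$ and $2G-F=3aF'-2F=0$. So Proposition \ref{integral} applies, with integrand
\[Z=6a^{2/3}(a-1)+2a^{-1/3}b^2.\]
With $t=a^{1/3}$, the left side of \eqref{Z} is
\[3(t-1)^2(t^2+t+1)(1+t-t^2)+\Big(\frac2t-1\Big)b^2.\]
Both $1+t-t^2$ and $\frac2t-1$ are positive for $0<t\leq2^{1/3}$.

\textbf{Case c.} Now $b\leq a$, so $a=0$ on $M\setminus U$. Choose
\[G=3a,\qquad
F=\begin{cases}0,&a\leq\frac1{12},\\ 6a-\frac12,&\frac1{12}\leq a\leq\frac12,\\ 5a,&a\geq\frac12,\end{cases}
\qquad h=2-\frac{2F}{3a},\]
with $h(0)=2$. Condition (1) of Proposition \ref{integral} holds, as do the inequalities $3aG'\geq G$ and $2G\geq F$. Since $9a^2-b^2\geq8b^2$, the remaining condition follows from
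\[(3aF'-2F)^2\leq192a(6a-F).\]
This is trivial on the first piece. On the second it reads $(6a+1)^2\leq96a$, which holds at both endpoints and hence throughout. On the third it reads $25a^2\leq192a^2$.

We may therefore take $Z=6a(a-1)-hb^2$. The left side of \eqref{Z} becomes
\[3(a-1)^2-(h+1)b^2.\]
For $a\geq\frac12$ this equals $3(a-1)^2+\frac13b^2$. For $a<\frac12$ it is at least $3(1-a)^2-3a^2>0$.
\end{proof}

We can now prove the results of the introduction. From here on $\kappa=\frac13$, so \eqref{Kmax} reads $\lambda^++\lambda^-=2K_{\max}+\frac23$.

\begin{proof}[Proof of Theorem \ref{main1}]
Since $K\leq0$, we have $\lambda^\pm\leq2\kappa$. So Theorem \ref{half1} applies to both $\WW^+$ and $\WW^-$.

(a) By \eqref{euler} and \eqref{A},
\[8\pi^2\chi\leq\int_M\big(2\lambda^++2\lambda^-+\tfrac23\big)dv=\int_M(2+4K_{\max})\,dv.\]
Equality holds exactly when each of $\WW^\pm$ is zero or of K\"ahler type. Proposition \ref{parallel} identifies these metrics.

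For (b) and (c), choose the orientation so that $\tau\geq0$.

(b) Apply \eqref{B} to $\WW^+$ and \eqref{A} to $\WW^-$. By \eqref{euler} and \eqref{sign},
\begin{align*}
6\pi^2(2\chi+\tau)&=\int_M\big(2|\WW^+|^2+|\WW^-|^2+1\big)dv\\
&\leq\int_M\big(\tfrac53+2\lambda^++2\lambda^-\big)dv\\
&=\int_M(3+4K_{\max})\,dv\leq3\Vol(M).
\end{align*}
If equality holds, then $\WW^+$ is of K\"ahler type, $\WW^-$ is zero or of K\"ahler type, and $K_{\max}\equiv0$. The last condition rules out $\WW^-=0$, so $M$ is covered by the bidisk. Conversely, quotients of the bidisk give equality at every step.

(c) By \eqref{C}, $\int_M|\WW^+|^2dv\leq\frac89\Vol(M)$. Therefore
\[4\pi^2(8\chi-21\tau)=\int_M\big(\tfrac83-3|\WW^+|^2+11|\WW^-|^2\big)dv\geq0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $K\leq-\frac1{12}$, then $\lambda^+\leq\frac12=\frac32\kappa$. If $K\leq0$, then $\lambda^+\leq2\kappa$. So each hypothesis implies the corresponding one in Theorem \ref{half2}, and $\int_M|\WW^+|^2dv\leq\frac23\Vol(M)$. By \eqref{euler} and \eqref{sign},
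\begin{align*}
4\pi^2(2\chi+3\tau)&=\int_M\big(2|\WW^+|^2+\tfrac23\big)dv\leq2\Vol(M),\\
8\pi^2(\chi-3\tau)&=\int_M\big(\tfrac23-|\WW^+|^2+3|\WW^-|^2\big)dv\geq0.
\end{align*}
Equality in the first line means that $\WW^+$ is of K\"ahler type. Equality in the second means that, in addition, $\WW^-=0$. Proposition \ref{parallel} and the examples of Section \ref{prelim} complete the proof.
\end{proof}

Theorem \ref{half2} can also be applied to a K\"ahler metric with its orientation reversed.

\begin{coro}
Let $(M,g)$ be a compact K\"ahler surface with $\Rc=-g$ and holomorphic sectional curvature at most $-\frac5{12}$. Then $c_1^2\geq2c_2$, with equality if and only if $(M,g)$ is covered by the bidisk.
\end{coro}
\begin{proof}
Complex lines correspond to the forms $(\omega^++\omega^-)/\sqrt2$ in which $\omega^+$ is the unit K\"ahler form. So the largest holomorphic sectional curvature at a point is $\frac12\lambda^--2\kappa$, and the hypothesis says that $\lambda^-\leq\frac32\kappa$. By Theorem \ref{half2}(a),
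\[\int_M|\WW^-|^2dv\leq6\kappa^2\Vol(M)=\int_M|\WW^+|^2dv.\]
Hence $c_1^2-2c_2=3\tau\geq0$. Equality holds exactly when $\WW^-$ is also of K\"ahler type, and Proposition \ref{parallel} applies.
\end{proof}

\end{document}
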